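\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\dH}{\dim_{\mathrm{H}}}
\newcommand{\dB}{\dim_{\mathrm{B}}}
\newcommand{\dP}{\dim_{\mathrm{P}}}
\newcommand{\dA}{\dim_{\mathrm{A}}}
\newcommand{\udB}{\overline{\dim}_{\mathrm{B}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbf{W}}

\allowdisplaybreaks

\title{Slices of self-affine carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Furstenberg's slicing problem for a Bedford-McMullen carpet $F$ with multiplicatively independent bases. The theorem of Shmerkin and Wu suggests that every line not parallel to an axis should meet $F$ in dimension at most $\max\{0,\dim F-1\}$. For Hausdorff dimension we prove that this `expected bound' holds whenever $\dH F \geq 3/2$, that it is false in general, and that the threshold $3/2$ is sharp. Our main result is an exact formula: the largest Hausdorff dimension of the intersection of $F$ with a $C^1$ curve nowhere parallel to an axis is
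\[
\max\big\{0,\ \dH F-1,\ (\dA F-1)/2\big\},
\]
where $\dA$ is the Assouad dimension. We also find the corresponding formula for the box and packing dimensions, where the expected bound can again fail for lines.
\\ \\
\emph{Mathematics Subject Classification} 2020: primary: 28A80; secondary: 37C45, 11K55. \\ \\
\emph{Key words and phrases}: self-affine carpet, slice, Furstenberg's conjecture, Hausdorff dimension, box dimension, Assouad dimension.
\end{abstract}

\section{Introduction}

Self-affine carpets are the standard test of whether a dimension formula survives non-conformal scaling. Fraser \cite{inhom} showed that the expected formula for the box dimension of an inhomogeneous attractor does not: his \emph{fractal combs} have larger dimension than both of the sets from which they are built. The reason is that the horizontal and vertical structures visible at one scale are created at different stages of the construction, and so can be made large separately. In this paper we follow this mechanism to a central question about carpets, the analogue of Furstenberg's slicing conjecture. We compute how large the mechanism can make a slice, and prove that no slice is larger. The extremal examples are homogeneous versions of the combs.

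\subsection{Slices and the expected bound}

Let $E$ be a Borel subset of the plane. Marstrand \cite{marstrand} proved that, for Hausdorff dimension,
\begin{equation} \label{expected}
\dim (E \cap \ell) \ \leq \ \max\{0, \ \dim E-1\}
\end{equation}
for almost every line $\ell$ in any given direction, and that the right hand side cannot be lowered. If $E$ has enough arithmetic structure, one hopes that there are no exceptions apart from the obvious ones. Call a line \emph{non-principal} if it is parallel to neither axis. Furstenberg \cite{furstenberg} conjectured that (\ref{expected}) holds for every non-principal line if $E = A \times B$, where $A$ and $B$ are closed and invariant under multiplication modulo one by integers $m$ and $n$ with $\log m/\log n$ irrational. This was proved independently by Shmerkin \cite{shmerkin} and Wu \cite{wu}, and a third proof was given by Austin \cite{austin}.

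It is natural to allow curves as well as lines. By a \emph{transverse curve} we mean the graph of a $C^1$ function $f:[0,1] \to \mathbb{R}$ whose derivative never vanishes. All our sets lie in the unit square, so non-principal lines are a special case. We write $\dH$, $\dP$, $\udB$ and $\dA$ for the Hausdorff, packing, upper box and Assouad dimensions, give the empty set dimension zero, and put $t_+ = \max\{t,0\}$.

\subsection{Self-affine carpets}

Products are very special among the sets invariant under $(x,y) \mapsto (mx,ny)$, and the basic examples which are not products are the carpets of Bedford \cite{bedford} and McMullen \cite{mcmullen}. Fix integers $n>m \geq 2$ and a non-empty digit set $D \subseteq \{0,\dots,m-1\} \times \{0,\dots,n-1\}$. The \emph{carpet} $F$ is the attractor of the maps
\[
S_{(i,j)}(x,y) \ = \ \Big( \frac{x+i}{m}, \ \frac{y+j}{n} \Big), \qquad (i,j) \in D.
\]
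Let $\theta = \log m/\log n \in (0,1)$, and call $F$ \emph{independent} if $\theta$ is irrational. Let $N_i$ be the number of digits in column $i$, let $N = |D|$ and $N_{\max} = \max_i N_i$, and let $M$ be the number of non-empty columns. By \cite{bedford, mcmullen} and Mackay \cite{mackay},
\begin{gather*}
\dH F = \log_m \sum_i N_i^\theta, \qquad \dB F = \dP F = \log_m M+\log_n (N/M), \\
\dA F = \log_m M + \log_n N_{\max}.
\end{gather*}
These three numbers are distinct unless $F$ has \emph{uniform fibres}, that is, all the non-zero $N_i$ are equal.

Ferguson, Jordan and Shmerkin \cite{fjs} showed that the non-principal projections of an independent carpet all have the expected Hausdorff dimension. Whether its non-principal slices all satisfy (\ref{expected}) is a question discussed in Fraser's survey \cite{survey} and by Algom and Wu \cite{algomwu}. Algom \cite{algom} proved (\ref{expected}) for the Assouad dimension. The best bounds known to us for the other dimensions are those of \cite{algomwu}:
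\begin{equation} \label{aw}
\dim (F \cap \ell) \ \leq \ \frac{\dim F}{\dA F}\,(\dA F-1)_+ \qquad \text{for } \dim = \dH, \ \dP.
\end{equation}
This gives (\ref{expected}) only if $F$ has uniform fibres or $\dA F \leq 1$. Large slices are known for some irreducible self-affine sets \cite{bky}, but they lie in directions of strong contraction, which for a carpet means the excluded vertical direction.

\section{Results}

Our main theorem solves the slicing problem for transverse curves.

\begin{thm} \label{main}
Let $F$ be an independent carpet. Then
\[
\max_\Gamma \, \dH (F \cap \Gamma) \ = \ \max \Big\{0, \ \dH F-1, \ \frac{\dA F-1}{2} \Big\}
\]
and
\[
\max_\Gamma \, \dP (F \cap \Gamma) \ = \ \max_\Gamma \, \udB (F \cap \Gamma) \ = \ \max \Big\{0, \ \dB F-1, \ \frac{\dA F-1}{1+\theta} \Big\},
\]
where the maxima on the left are over all transverse curves and are attained.
\end{thm}

The proof is in Section \ref{proofs}. Its upper bounds imply (\ref{aw}), and they establish the expected bound for a large class of carpets without uniform fibres.

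\begin{cor} \label{criterion}
Let $F$ be an independent carpet. The expected bound (\ref{expected}) holds for every transverse curve
\begin{itemize}
\item[(1)] for Hausdorff dimension if and only if $\dA F-1 \leq 2 \, (\dH F-1)_+$,
\item[(2)] for upper box (or packing) dimension if and only if $\dA F-1 \leq (1+\theta)(\dB F-1)_+$.
\end{itemize}
\end{cor}

The theorem also applies to arbitrary invariant sets, through approximation by carpets.

\begin{cor} \label{invariant}
Suppose $\theta$ is irrational, and let $K \subseteq [0,1]^2$ be the lift of a closed subset of the torus which is mapped into itself by $(x,y) \mapsto (mx,ny)$. Then every transverse curve $\Gamma$ satisfies
\[
\dH (K \cap \Gamma) \ \leq \ \max\{ \dH K-1, \ 1/2\}.
\]
In particular, if $\dH K \geq 3/2$, then (\ref{expected}) holds for Hausdorff dimension and every non-principal line.
\end{cor}

\begin{proof}
Let $F_r \supseteq K$ be the carpet with bases $m^r,n^r$ whose digits are the blocks of length $r$ occurring in expansions of points of $K$. Kenyon and Peres \cite{kenyonperes} showed that $\dH F_r \to \dH K$. Apply Theorem \ref{main} to $F_r$, using $\dA F_r \leq 2$.
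\end{proof}

A line is far more rigid than a $C^1$ curve, so one might still hope that (\ref{expected}) always holds for lines. It does not.

\begin{thm} \label{lines}
\begin{itemize}
\item[(1)] Let $1 \leq h \leq a \leq 2$ with $a>1$, and let $\varepsilon>0$. There is an independent carpet $F$ with $|\dH F-h|<\varepsilon$ and $|\dA F-a|<\varepsilon$ whose intersection with the diagonal $y=x$ has Hausdorff dimension greater than $(a-1)/2-\varepsilon$.
\item[(2)] Suppose $n>m^2$ and $D$ contains the left column and the bottom row. Then for a dense set of $\alpha>0$ the line $y = \alpha x$ meets $F$ in a set of Hausdorff dimension at least
\[
\frac{\theta(1-2\theta)}{1-\theta-\theta^2}.
\]
\end{itemize}
\end{thm}

Part (1) and Marstrand's theorem show that, in the range $\dH F \geq 1$, the first formula in Theorem \ref{main} is the best possible bound for lines which depends continuously on $\dH F$ and $\dA F$. Taking $a=2$ shows that neither of the constants $1/2$ and $3/2$ in Corollary \ref{invariant} can be lowered, even for carpets and the diagonal. The bases in part (1) have a common factor, but part (2) gives counterexamples with coprime bases too. Both parts are proved in Section \ref{examples}.

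For the box and packing dimensions we can decide the question for lines for each individual carpet containing a full row. Such a carpet contains a horizontal segment of length one.

\begin{thm} \label{boxlines}
Suppose $D \supseteq \{0,\dots,m-1\} \times \{j_0\}$. Then a Baire generic line $\ell$ meeting the segment $(0,1) \times \{j_0/(n-1)\}$ satisfies
\[
\dP (F \cap \ell) \ \geq \ (1-\theta)(\dA F-1)+\theta^2(\dB F-1).
\]
Consequently, if $F$ is also independent, then (\ref{expected}) holds for upper box (or packing) dimension and every non-principal line if and only if $N_{\max} \leq (N/m)^{1+\theta}$.
\end{thm}

The upper bounds in Theorem \ref{main} follow the strategy of Furstenberg \cite{furstenberg}, completed by Wu \cite{wu}, simplified by Austin \cite{austin} and adapted to carpets in \cite{algom, algomwu}. On magnifying a slice, its slope is driven by an irrational rotation. This has zero entropy and so is nearly independent of the digits. We prove a self-contained local version of this principle, valid for arbitrary digit sequences, and then optimise over the way in which scales $m^{-s}$ and $m^{-\theta s}$ share the same digits. The lower bounds use digit frequencies which oscillate on a logarithmic scale, an idea we take from Das and Simmons \cite{dassimmons}. Theorems \ref{lines}(2) and \ref{boxlines} use slopes with very good rational approximations. Banaji \cite{banaji} recently used a parameter of this kind to construct a self-affine set with no box dimension.

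We do not determine the largest dimension of a \emph{linear} slice of a given carpet when the expected bound fails for curves. In particular, we do not know whether an independent carpet with $\dH F<1$ can have a non-principal linear slice of positive Hausdorff dimension. It would also be interesting to treat the Lalley-Gatzouras and Bara\'nski classes considered in \cite{inhom}, where the slope is no longer driven by a rotation.

\section{Examples} \label{examples}

\subsection{Homogeneous fractal combs}

Let $F^{m,n}$ be the carpet whose digit set consists of the left column and the bottom row. A point belongs to $F^{m,n}$ when its coordinates have expansions, in bases $m$ and $n$ respectively, which are never both non-zero in the same position. The carpet $F^{2,n}$ is obtained from the inhomogeneous comb of \cite{inhom} by adding one map, which generates the condensation set $[0,1] \times \{0\}$. We have
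\[
\dH F^{m,n} = \log_m(2m-1), \qquad \dB F^{m,n} = 1+\log_n \frac{m+n-1}{m}, \qquad \dA F^{m,n} = 2.
\]
Since $\log_2 3>3/2$, every independent comb with $m=2$ satisfies the expected bound for Hausdorff dimension. For example, consider the numbers $x \in [0,1]$ such that, for every $k$, the $k$th binary digit or the $k$th ternary digit of $x$ is zero. They form a set of Hausdorff dimension at most $\log_2 3-1<0.585$, where (\ref{aw}) gives $0.792\dots$

By Theorem \ref{boxlines}, $F^{2,3}$ also satisfies the expected bound for box dimension, but $F^{2,5}$ does not. Indeed $\dB F^{2,5}-1 < 0.683$, whereas a generic line through its base cuts out a set of packing dimension between $0.695$ and $0.699$.

\subsection{A counterexample on the diagonal} \label{diagonal}

We now prove Theorem \ref{lines}(1). We use the following standard fact, see \cite[Chapter 1]{bishopperes}. Let $0 \in U \subseteq \{0,\dots,m-1\}$ and $S \subseteq \mathbb{N}$, and let $X(U,S)$ be the set of numbers whose base $m$ digits lie in $U$ at positions in $S$ and vanish elsewhere. Then
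\begin{equation} \label{density}
\dH X(U,S) \ = \ \underline{d}(S) \, \log_m |U|,
\end{equation}
where $\underline{d}$ denotes lower density.

Let $m$ be a power of $2$ and let $n = 3m^2$. Then $\theta$ is irrational, $\theta<1/2$, and $\theta \to 1/2$ as $m \to \infty$. Suppose that $D$ contains the left column and $U \times \{0\}$. Fix an odd positive integer $q$, put $\lambda = 2^{1/q}$, and assume that $m$ is so large that $2\theta\lambda>1$. For large $j$ set
\[
a_j = \big\lceil (\lambda^{2j}/2+1)/\theta \big\rceil, \qquad l_j = \lfloor \lambda^{2j+1} \rfloor -2, \qquad S = \mathbb{N} \cap \bigcup_j \, (a_j,l_j].
\]
Writing $I_i = (\lambda^i, \lambda^{i+1}]$, we have $(a_j,l_j] \subseteq I_{2j}$.

Let $x \in X(U,S)$, and write $x = \sum_j \xi_j$, where $\xi_j$ is the contribution of the digits in positions $(a_j,l_j]$. Then $\xi_j<m^{-a_j} \leq n^{-\lfloor \theta a_j \rfloor}$. Also $\xi_j \in m^{-l_j}\Z \subseteq n^{-\lceil l_j/2 \rceil}\Z$, because $m^2$ divides $n$. So the non-zero base $n$ digits of $\xi_j$ lie in positions
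\[
\big( \lfloor \theta a_j \rfloor, \ \lceil l_j/2 \rceil \big] \ \subseteq \ \big(\lambda^{2j}/2, \ \lambda^{2j+1}/2\big] \ = \ I_{2j-q}.
\]
These intervals are disjoint from each other and, since $q$ is odd, from $S$. Hence $x$ has a base $n$ expansion which vanishes on $S$, and $(x,x) \in F$. The lower density of $S$ is attained along the $a_j$, and summing a geometric series in (\ref{density}) gives
\begin{equation} \label{diagbound}
\dH \big(F \cap \{y=x\}\big) \ \geq \ \frac{2\theta\lambda-1}{\lambda^2-1} \, \log_m |U|.
\end{equation}
Given $h$ and $a$, take $|U| = \lceil m^{a-1} \rceil$. Let $D$ consist of the left column together with the lowest $\lceil n^{1+h-a} \rceil$ digits in each other column indexed by $U$. As $m \to \infty$ we have $\dH F \to h$ and $\dA F \to a$, while the right hand side of (\ref{diagbound}) tends to $(a-1)/(\lambda+1)$. Taking $q$ large completes the proof. \hfill \qed

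\medskip

For an explicit example take $q=1$ and the comb $F^{32,\,3072}$. Its Hausdorff dimension is less than $1.196$, but its diagonal has Hausdorff dimension greater than $0.242$.

\subsection{A counterexample with coprime bases}

We now prove Theorem \ref{lines}(2), so $\theta<1/2$. Fix $\alpha_0>0$, an integer $c$ with $m^c \geq 2(\alpha_0+1)$, and a large integer $l_0$. For $j \geq 1$ define
\[
a_j = \lceil l_{j-1}/\theta \rceil, \qquad l_j = \lfloor (a_j-l_{j-1})/\theta \rfloor -1.
\]
Then $l_j = a_j(1-\theta)/\theta+O(1)$, so $l_{j-1}<a_j<a_j+c<l_j$ if $l_0$ is large. Moreover
\[
m^{-a_j} \leq n^{-l_{j-1}} \qquad \text{and} \qquad m^{l_j}n^{-a_j} \leq \tfrac12 \, n^{-l_{j-1}}.
\]
Let $\alpha_j$ be the least multiple of $m^{l_j}n^{-a_j}$ which is at least $\alpha_{j-1}$. The $\alpha_j$ increase to a limit $\alpha \leq \alpha_0+n^{-l_0}$, so the slopes obtained in this way are dense in $(0,\infty)$.

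Let $U = \{0,\dots,m-1\}$ and $S = \mathbb{N} \cap \bigcup_{j \geq 1} (a_j+c,l_j]$. Given $x \in X(U,S)$, let $x^{(j)}$ be the truncation of its expansion after position $l_j$, and put $y^{(j)} = \alpha_j x^{(j)}$. Then $y^{(0)} = 0$, $y^{(j)} \in n^{-a_j}\Z$, and
\[
0 \ \leq \ y^{(j)}-y^{(j-1)} \ = \ \alpha_j \big(x^{(j)}-x^{(j-1)}\big)+(\alpha_j-\alpha_{j-1})\,x^{(j-1)} \ < \ n^{-l_{j-1}}.
\]
So the non-zero base $n$ digits of $y^{(j)}-y^{(j-1)}$ lie in positions $(l_{j-1},a_j]$. Summing over $j$, we see that $\alpha x$ has a base $n$ expansion which vanishes on $S$, and hence $(x,\alpha x) \in F$. Finally $a_{j+1} = a_j(1-\theta)/\theta^2+O(1)$, which gives
\[
\underline{d}(S) \ = \ \frac{(1-\theta)/\theta-1}{(1-\theta)/\theta^2-1} \ = \ \frac{\theta(1-2\theta)}{1-\theta-\theta^2}.
\]
The result follows from (\ref{density}). \hfill \qed

\medskip

If $n = m^3+1$ and $m \to \infty$, this lower bound tends to $1/5$, while $\dH F^{m,n} \to 1$.

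\section{Proofs} \label{proofs}

\subsection{Preliminary results}

For $\omega = ((x_k,y_k))_{k \geq 1} \in D^{\mathbb{N}}$ let $\Pi(\omega) = (\sum_k x_k m^{-k}, \sum_k y_k n^{-k})$, so that $F = \Pi(D^{\mathbb{N}})$. For an integer $s \geq 0$ put $s^* = \lfloor \theta s \rfloor$ and
\[
Q_s(\omega) \ = \ (x_1,\dots,x_s; \ y_1,\dots,y_{s^*}).
\]
We identify $Q_s(\omega)$ with the closed grid rectangle determined by these digits, and call it an \emph{approximate square of level} $s$. It has width $m^{-s}$ and height $n^{-s^*} \in [m^{-s}, n \, m^{-s})$.

Let $\mathcal{P}$ be the set of probability vectors indexed by the non-empty columns, and for $p \in \mathcal{P}$ put
\[
u(p) = -\sum_i p_i \log_m p_i, \qquad v(p) = \sum_i p_i \log_n N_i.
\]
The maxima of $u$ and $v$ are $\overline{u} = \log_m M$ and $\overline{v} = \log_n N_{\max}$. By Jensen's inequality and the dimension formulae,
\begin{equation} \label{maxima}
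\begin{gathered}
\max_{\mathcal{P}} \, (u+v) = \dH F, \qquad \max_{\mathcal{P}} \, (\theta u+v) = \log_n N, \\
(1-\theta)\overline{u}+\log_n N = \dB F, \qquad \overline{u}+\overline{v} = \dA F.
\end{gathered}
\end{equation}
The two maxima are attained when $p_i$ is proportional to $N_i^\theta$ and to $N_i$, respectively.

Shannon entropy $H$ is taken in base $m$. For $\tau \in \mathbb{R}/\Z$, let $[\tau]_L$ be the arc $[km^{-L},(k+1)m^{-L})$ containing $\tau$. The following lemma is the only place where we use that $\theta$ is irrational.

\begin{lma} \label{pinsker}
Let $\theta$ be irrational and let $(W_j,\tau_j)_{j \geq 0}$ be a stationary process, where $W_j$ takes finitely many values, $\tau_j \in \mathbb{R}/\Z$ and $\tau_{j+1} = \tau_j+\theta$. Then $\tau_0$ is uniformly distributed and
\[
H\big( [\tau_0]_L \mid W_0,\dots,W_{L-1} \big) \ = \ L-o(L).
\]
\end{lma}

\begin{proof}
The law of $\tau_0$ is invariant under an irrational rotation, so it is uniform. Extend the process to negative times, and let $\xi_j$ be the indicator of $\tau_j \in [0,1/2)$. The process $\xi$ has entropy rate $h(\xi)=0$, and $(\xi_j)_{j \in \Z}$ generates the same $\sigma$-algebra as any single $\tau_j$. Pinsker's formula (see \cite{glasner}) gives
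\[
h(W) \ \leq \ h(W,\xi) \ = \ h(\xi)+H\big(W_0 \mid (W_j)_{j<0}, (\xi_j)_{j \in \Z}\big) \ = \ H\big(W_0 \mid (W_j)_{j<0}, \tau_0\big).
\]
By the chain rule and stationarity, $H(W_0,\dots,W_{L-1} \mid \tau_0) \geq L\,h(W)$. The mutual information between $\tau_0$ and $(W_0,\dots,W_{L-1})$ is therefore at most $H(W_0,\dots,W_{L-1})-L\,h(W) = o(L)$. Since $H([\tau_0]_L) = L$, the lemma follows.
\end{proof}

\subsection{A local slicing inequality}

For real $t \geq 0$, let $p_L(t,\omega) \in \mathcal{P}$ be the frequency vector of the digits $x_{\lfloor t \rfloor+1},\dots,x_{\lfloor t \rfloor+L}$. Near scale $m^{-s}$ the carpet looks like a product. Its horizontal factor is governed by the column digits near position $s$, and its vertical factor by the column digits near position $\theta s$. The next proposition says that, on average, slices obey the expected bound for these local products.

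\begin{prop} \label{local}
Let $F$ be independent and let $\Gamma$ be a transverse curve. For $T$ in an unbounded set of integers, let $\nu_T$ be a Borel probability measure on $\Pi^{-1}(\Gamma)$, and let $H_T(s)$ be the entropy of $Q_s$ with respect to $\nu_T$. Let $w_T$ be finitely supported probability vectors on $\{0,1,\dots\}$ with $\sum_s |w_T(s+1)-w_T(s)| \to 0$, and put
\[
\gamma_T \ = \ \sum_s w_T(s) \big(H_T(s+1)-H_T(s)\big).
\]
Then
\[
\liminf_{T \to \infty} \gamma_T \ \leq \ \liminf_{L \to \infty} \, \limsup_{T \to \infty} \, \sup_{\omega} \, \sum_s w_T(s) \Big( u\big(p_L(s,\omega)\big)+v\big(p_L(\theta s,\omega)\big)-1 \Big)_+ .
\]
\end{prop}

\begin{proof}
Let $\Gamma$ be the graph of $f$. Implied constants depend only on $m$, $n$ and $f$. We have $\max_s w_T(s) \to 0$, and changing $w_T$ by $o(1)$ in total variation affects neither side. So we may assume that the least element of the support of $w_T$ tends to infinity.

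\medskip
\noindent \emph{Step 1: a stationary process.} Define $W_s = (x_{s+1},e_s)$, where $e_s = (x_k,y_k)$ with $k = s^*+1$ if $(s+1)^*>s^*$, and $e_s$ is a blank symbol otherwise. We call $x_{s+1}$ the \emph{current digit} of $W_s$. If $e_s$ is not blank, we call $x_k$ the \emph{old digit} and $y_k$ the \emph{row digit} of $W_s$. Any $L$ consecutive symbols $W_s$ contain $\theta L+O(1)$ old digits. Also define
\[
\alpha_s \ = \ n^{s^*}m^{-s} f'\Big( \sum_{k \leq s} x_k m^{-k} \Big), \qquad \tau_s \ = \ -\log_n |\alpha_s| \mod 1.
\]
Thus $\alpha_s$ is the approximate slope of $\Gamma$ once $Q_s$ is rescaled to the unit square. It is a function of $(s,Q_s)$, and $|\alpha_s|$ stays in a fixed compact subset of $(0,\infty)$. Since $f'$ is uniformly continuous, $\tau_{s+1}-\tau_s \to \theta$ uniformly in $\omega$.

Choose $s$ according to $w_T$ and, independently, $\omega$ according to $\nu_T$. Pass to a subsequence along which the law of $(W_{s+j},\tau_{s+j})_{j \geq 0}$ converges weakly. By the assumption on $w_T$ the limit is stationary, and so it satisfies the hypotheses of Lemma \ref{pinsker}. By Birkhoff's theorem, in the limit process the frequencies of the current digits and of the old digits converge almost surely to random vectors $p', p \in \mathcal{P}$. Put
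\[
\Lambda \ = \ \E \big(u(p')+v(p)-1\big)_+ .
\]
Now $p_L(s,\omega)$ and $p_L(\theta s,\omega)$ are the frequency vectors of the first $L$ current digits and the first $L$ old digits in $W_s,W_{s+1},\dots$. For fixed $L$ they depend on boundedly many symbols. Hence the right hand side in the proposition is at least $\Lambda$, and it suffices to show that $\liminf \gamma_T \leq \Lambda$.

\medskip
\noindent \emph{Step 2: two points determine the slope.} Fix $L$, let $T$ be large in terms of $L$, and write $\W = (W_s,\dots,W_{s+L-1})$. Given $(s,Q_s)$, the word $\W$ and the square $Q_{s+L}$ determine each other. Therefore, as $T \to \infty$,
\begin{equation} \label{increment}
H(\W \mid s,Q_s) \ = \ \sum_s w_T(s)\big(H_T(s+L)-H_T(s)\big) \ = \ L\gamma_T+o(1).
\end{equation}
Let $\omega'$ be a copy of $\omega$ which is conditionally independent of $\omega$ given $(s,Q_s)$, and let $\W'$ be the corresponding word. Since $(s+L)^* \leq s$, the words $\W$ and $\W'$ have the same blanks and the same old digits.

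Rescale the common square $Q_s$ to the unit square. Let $z = (z_1,z_2)$ and $z' = (z_1',z_2')$ be the lower left corners of $Q_{s+L}(\omega)$ and $Q_{s+L}(\omega')$ in these coordinates. They are functions of $\W$ and $\W'$. Both are within $O(m^{-L})$ of the rescaled curve, whose slope is everywhere $\alpha_s+O(m^{-L})$ because $s$ is large. Hence
\begin{equation} \label{secant}
z_2-z_2' \ = \ \alpha_s(z_1-z_1')+O(m^{-L}).
\end{equation}
Let $R$ be the largest integer in $\{0,\dots,L\}$ with $|z_1-z_1'| \leq m^{-R}$. If $R<L$, then (\ref{secant}) determines $\alpha_s$, and hence $\tau_s$, to within $O(m^{R-L})$. So in all cases $\W$ and $\W'$ leave $O(m^R)$ possibilities for $[\tau_s]_L$, and
\begin{equation} \label{slopeentropy}
H\big([\tau_s]_L \mid \W,\W'\big) \ \leq \ \E R+O(1).
\end{equation}

\medskip
\noindent \emph{Step 3: counting the second point.} For $0 \leq r<L$, let $q_r'$ and $q_r$ be the frequency vectors of the current digits and the old digits in the last $L-r$ symbols of $\W'$. If there are no old digits there, take $q_r$ to be any fixed element of $\mathcal{P}$. Put
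\[
G_L(\W') \ = \ \max_{0 \leq r<L} \, (L-r)\big(u(q_r')+v(q_r)-1\big)_+ .
\]
Suppose we are given $\W$, the value $R=r$ and, if $r<L$, the vector $q_r'$. By (\ref{secant}) we have $|z-z'| = O(m^{-r})$, so there are $O(1)$ possibilities for the first $r$ symbols of $\W'$. There are at most $m^{(L-r)u(q_r')}$ possibilities for the remaining current digits. The remaining old digits are known, and an old digit $i$ allows $N_i$ row digits. So the number of possibilities for the remaining row digits is
\[
n^{(\theta(L-r)+O(1))\,v(q_r)} \ = \ O\big(m^{(L-r)v(q_r)}\big).
\]
In total there are $O(m^{L-r+G_L(\W')})$ possibilities for $\W'$. The pair $(R,q_R')$ takes only polynomially many values in $L$, and $\W'$ has the same law as $\W$. Thus
\begin{equation} \label{count}
H(\W' \mid \W) \ \leq \ L-\E R+\E\, G_L(\W)+O(\log L).
\end{equation}

\medskip
\noindent \emph{Step 4: conclusion.} Since $\tau_s$ is a function of $(s,Q_s)$, conditional independence gives
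\[
H\big(\W' \mid [\tau_s]_L,\W\big) \ \geq \ H(\W' \mid s,Q_s,\W) \ = \ H(\W \mid s,Q_s).
\]
Expanding $H(\W',[\tau_s]_L \mid \W)$ in two ways and using (\ref{slopeentropy}) and (\ref{count}), we obtain
\begin{eqnarray*}
H\big([\tau_s]_L \mid \W\big)+H(\W \mid s,Q_s) & \leq & H(\W' \mid \W)+H\big([\tau_s]_L \mid \W,\W'\big) \\
& \leq & L+\E\, G_L(\W)+O(\log L).
\end{eqnarray*}
Let $T \to \infty$. The joint law of the finite-valued variables $[\tau_s]_L$ and $\W$ converges to the corresponding law for the limit process, because the limiting law of $\tau_s$ has no atoms. By (\ref{increment}) and Lemma \ref{pinsker},
\[
L \, \liminf_{T \to \infty} \gamma_T \ \leq \ \E\, G_L+o(L),
\]
where $G_L$ is now evaluated on the first $L$ symbols of the limit process. Almost surely, for each $\varepsilon>0$, the vectors $q_r'$ and $q_r$ converge to $p'$ and $p$ as $L \to \infty$, uniformly for $r \leq (1-\varepsilon)L$. The remaining values of $r$ contribute at most $\varepsilon L$ to $G_L$. Hence $G_L/L \to (u(p')+v(p)-1)_+$ almost surely, and bounded convergence gives $\liminf \gamma_T \leq \Lambda$.
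\end{proof}

\subsection{Proof of the upper bounds in Theorem \ref{main}}

Let $\Gamma$ be a transverse curve which meets $F$. If $\dA F \leq 1$, then $u(p')+v(p) \leq 1$ for all $p,p' \in \mathcal{P}$. The right hand side in Proposition \ref{local} then vanishes, and the choice of $\nu_T$ and $w_T$ made below for box dimension shows that $\udB(F \cap \Gamma) = 0$. So assume that $\dA F>1$.

Given $\beta_1,\beta_2 \geq 0$ with $\beta_1+\beta_2 = \dA F-1$, define functions on $\mathcal{P}$ by
\[
\phi = (u-\overline{u}+\beta_1)_+, \qquad \psi = (v-\overline{v}+\beta_2)_+ .
\]
Then $\phi \leq \beta_1$, $\psi \leq \beta_2$ and, by (\ref{maxima}),
\begin{equation} \label{split}
\big(u(p')+v(p)-1\big)_+ \ \leq \ \phi(p')+\psi(p) \qquad \text{for all } p,p' \in \mathcal{P}.
\end{equation}
For fixed $\omega$ and $L$ write $\phi_t = \phi(p_L(t,\omega))$ and $\psi_t = \psi(p_L(t,\omega))$. Since $v$ is linear, $|\psi_t-\psi_{t'}| = O(1/L)$ whenever $|t-t'| \leq 1$. This lets us replace sums by integrals. All error terms below are uniform in $\omega$.

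\medskip
\noindent \textbf{Hausdorff dimension.} Take $\beta_1 = \beta_2 = (\dA F-1)/2$. If $\phi(p)$ and $\psi(p)$ are both positive, their sum is $u(p)+v(p)-1$. Hence
\[
\phi+\psi \ \leq \ \Lambda_{\mathrm{H}} \ := \ \max\{\beta_1, \ \dH F-1\}.
\]
Let $0<\gamma<\dH(F \cap \Gamma)$. Lifting a Frostman measure gives a probability measure $\nu$ on $\Pi^{-1}(\Gamma)$ for which each value of $Q_s$ has probability $O(m^{-\gamma s})$. Take $\nu_T = \nu$, so that $H_T(s) \geq \gamma s-O(1)$, and let $w_T(s)$ be proportional to $1/s$ on $\{1,\dots,T\}$. Summation by parts gives $\liminf \gamma_T \geq \gamma$. On the other hand, since $dt/t$ is invariant under dilation,
\begin{eqnarray*}
\sum_s w_T(s)(\phi_s+\psi_{\theta s}) & = & \frac{1}{\log T} \int_1^T (\phi_t+\psi_{\theta t}) \, \frac{dt}{t} \ + \ O(1/L)+o(1) \\
& = & \frac{1}{\log T} \int_1^T (\phi_t+\psi_t) \, \frac{dt}{t} \ + \ O(1/L)+o(1),
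\end{eqnarray*}
and this is at most $\Lambda_{\mathrm{H}}+O(1/L)+o(1)$. Proposition \ref{local} and (\ref{split}) give $\gamma \leq \Lambda_{\mathrm{H}}$, as required.

\medskip
\noindent \textbf{Box dimension.} Take $\beta_1 = (\dA F-1)/(1+\theta)$ and $\beta_2 = \theta\beta_1$. If one of $\phi(p)$ and $\psi(p)$ vanishes, then $\theta\phi(p)+\psi(p) \leq \theta\beta_1$. If neither does, then (\ref{maxima}) gives
\[
\theta\phi(p)+\psi(p)+(1-\theta)\beta_1 \ \leq \ \log_n N-\theta\overline{u}-\overline{v}+\beta_1+\beta_2 \ = \ \dB F-1.
\]
Hence
\[
\theta\phi+\psi+(1-\theta)\beta_1 \ \leq \ \Lambda_{\mathrm{B}} \ := \ \max\{\beta_1, \ \dB F-1\}.
\]
Choose one point of $\Pi^{-1}(\Gamma)$ for each value which $Q_T$ takes on this set, and let $\nu_T$ be uniform on these points. Let $w_T$ be uniform on $\{0,\dots,T-1\}$. Then $\gamma_T = H_T(T)/T$, which tends to $\udB(F \cap \Gamma)$ along a suitable sequence of $T$. On the other hand,
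\begin{eqnarray*}
\sum_s w_T(s)(\phi_s+\psi_{\theta s}) & = & \frac1T \int_0^T (\phi_t+\psi_{\theta t}) \, dt \ + \ O(1/L) \\
& = & \frac{1}{\theta T} \int_0^{\theta T} (\theta\phi_t+\psi_t) \, dt \ + \ \frac1T \int_{\theta T}^T \phi_t \, dt \ + \ O(1/L),
\end{eqnarray*}
and this is at most $\Lambda_{\mathrm{B}}+O(1/L)$. Proposition \ref{local} and (\ref{split}) give $\dP(F \cap \Gamma) \leq \udB(F \cap \Gamma) \leq \Lambda_{\mathrm{B}}$. \hfill \qed

\subsection{Proof of the lower bounds in Theorem \ref{main}}

We first show that the local bound of Proposition \ref{local} can be achieved for prescribed digit frequencies.

\begin{prop} \label{curves}
Let $p:[0,\infty) \to \mathcal{P}$ be a step function with finitely many values and $o(\sqrt{T})$ discontinuities in $[0,T]$. Put
\[
\Theta(T) \ = \ \int_0^T \big( u(p(t))+v(p(\theta t))-1 \big)_+ \, dt.
\]
Then there is a transverse curve $\Gamma$ with
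\[
\dH(F \cap \Gamma) \ \geq \ \liminf_{T \to \infty} \frac{\Theta(T)}{T} \qquad \text{and} \qquad \dP(F \cap \Gamma) \ \geq \ \limsup_{T \to \infty} \frac{\Theta(T)}{T}.
\]
\end{prop}

\begin{proof}
Replacing $p(t)$ by $p(j^2)$ on each interval $[j^2,(j+1)^2)$ changes $\Theta(T)$ by $o(T)$, so we assume that $p$ is constant on these intervals. Call a word of column digits in positions $(j^2,(j+1)^2]$ \emph{typical} if it uses only digits in the support of $p(j^2)$, and in each of its prefixes every digit count is within $j^{2/3}$ of the value predicted by $p(j^2)$. By Kolmogorov's maximal inequality, a random word with independent digits of law $p(j^2)$ is typical with probability tending to one. So there are $m^{(2j+1)u(p(j^2))+o(j)}$ typical words.

Start with one value of $Q_{j_1^2}$, where $j_1$ is large. Suppose that we have retained an approximate square of level $j^2$, and put $s = (j+1)^2$. Its \emph{candidates} are the squares of level $s$ obtained by adding a typical word of column digits and any row digits permitted by $D$. The new row digits occupy positions $((j^2)^*,s^*]$. The column digits in these positions have already been chosen, and for large $j$ they come from boundedly many typical words. So the number of candidates is $m^{I_j+o(j)}$, uniformly over retained squares, where
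\[
I_j \ = \ \int_{j^2}^{(j+1)^2} \big( u(p(t))+v(p(\theta t)) \big) \, dt.
\]
The given square meets $O(m^{2j+1})$ of the strips $\{km^{-s} \leq y-x<(k+1)m^{-s}\}$, $k \in \Z$. Choose the strip containing the most lower left corners of candidates. These corners have distinct first coordinates, since candidates have height at least $m^{-s}$. Keep every $j$th one from left to right. Discarding further candidates if necessary, we retain $b_j \geq 1$ of them, where $b_j$ is the same for all squares of level $j^2$ and
\[
\log_m b_j \ \geq \ \big(I_j-(2j+1)\big)_+ -o(j).
\]
The integrand in $I_j$ is constant for all but $o(J)$ of the indices $j<J$. Hence
\begin{equation} \label{branching}
\sum_{j_1 \leq j<J} \log_m b_j \ \geq \ \Theta(J^2)-o(J^2).
\end{equation}
Let $E \subseteq F$ be the compact limit set, and let $\mu$ be the measure on $E$ which divides mass equally at each step. A ball of radius $m^{-J^2}$ meets $O(1)$ squares of level $J^2$. Since $(J+1)^2/J^2 \to 1$, it follows from (\ref{branching}) that the lower and upper local dimensions of $\mu$ are everywhere at least $\liminf \Theta(T)/T$ and $\limsup \Theta(T)/T$, respectively. These numbers therefore bound from below the Hausdorff and packing dimensions of every set of positive $\mu$-measure.

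It remains to find the curve. If $(x,y),(x',y') \in E$ lie in different retained candidates of the same square of level $j^2$, then
\[
|x-x'| \ \geq \ (j-1)\,m^{-(j+1)^2} \qquad \text{and} \qquad |(y-y')-(x-x')| \ = \ O\big(m^{-(j+1)^2}\big).
\]
So $E$ is the graph of a function on a compact set, and its difference quotients tend to $1$ uniformly as $|x-x'| \to 0$. By Whitney's extension theorem, $E$ lies in the graph of a $C^1$ function $f$ with $f'=1$ on that compact set. Choose a closed interval on which $f'>0$ and over which $E$ has positive $\mu$-measure. Extending $f$ linearly outside this interval gives the required transverse curve.
\end{proof}

Let $p^{\mathrm{u}}$ be the uniform vector in $\mathcal{P}$, and let $p^{\mathrm{v}}$ be concentrated on a column with $N_{\max}$ digits. Then $u(p^{\mathrm{u}})+v(p^{\mathrm{v}}) = \dA F$. We apply Proposition \ref{curves} to four step functions, one for each non-zero term in Theorem \ref{main}. Their values on a bounded initial interval are irrelevant.

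\begin{itemize}
\item[(1)] Let $p$ be constantly equal to the maximiser of $u+v$. Then $\Theta(T)/T \geq \dH F-1$.

\item[(2)] Write $t = \theta^{-(i+\lambda)}$ with $i \in \mathbb{N}$ and $\lambda \in [0,1)$. Put $p(t) = p^{\mathrm{u}}$ if $i+\lfloor \lambda\sqrt{i} \rfloor$ is even and $p(t) = p^{\mathrm{v}}$ otherwise. There are $O((\log T)^{3/2})$ discontinuities in $[0,T]$, and the set where $p(t) = p^{\mathrm{u}}$ has density $1/2$. Outside a set of $\lambda$ of measure $O(i^{-1/2})$ we have $\lfloor \lambda\sqrt{i} \rfloor = \lfloor \lambda\sqrt{i-1} \rfloor$, and then $p(t)$ and $p(\theta t)$ are defined by opposite parities. So $p(t) = p^{\mathrm{u}}$ and $p(\theta t) = p^{\mathrm{v}}$ on a set of density $1/2$, and $\liminf \Theta(T)/T \geq (\dA F-1)/2$.

\item[(3)] Let $T_i = 2^{2^i}$. Let $p$ equal the maximiser of $\theta u+v$ on $[T_{i-1},\theta T_i)$, and equal $p^{\mathrm{u}}$ on $[\theta T_i,T_i)$. Dropping the positive part in the definition of $\Theta$ and using (\ref{maxima}), we get
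\[
\Theta(T_i)/T_i \ \geq \ \log_n N+(1-\theta)\overline{u}-1-o(1) \ = \ \dB F-1-o(1).
\]

\item[(4)] Let $p = p^{\mathrm{u}}$ on the intervals $[\theta^{-2i},\theta^{-2i-1})$ and $p = p^{\mathrm{v}}$ elsewhere. For $T = \theta^{-2i-1}$ these intervals occupy a proportion $1/(1+\theta)+o(1)$ of $[0,T]$. So $\limsup \Theta(T)/T \geq (\dA F-1)/(1+\theta)$.
\end{itemize}
This completes the proof of Theorem \ref{main}. \hfill \qed

\subsection{Proof of Theorem \ref{boxlines}}

Here $M=m$, so $\dB F-1 = \log_n(N/m)$ and $\dA F-1 = \log_n N_{\max}$. Put
\[
\kappa \ = \ (1-\theta)\log_n N_{\max}+\theta^2 \log_n(N/m).
\]
Then $\kappa>\dB F-1$ exactly when $N_{\max}>(N/m)^{1+\theta}$. So the final assertion of the theorem follows from the first together with Corollary \ref{criterion}.

Let $J = (0,1) \times \{j_0/(n-1)\} \subseteq F$. For a finite word $w = w_1 \cdots w_k$ over $D$ write $S_w = S_{w_1} \circ \dots \circ S_{w_k}$, and call the open horizontal segment $S_w(J) \subseteq F$ a \emph{tooth}. Meeting a given tooth is an open condition on a non-principal line.

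\begin{lma} \label{teeth}
Let $I \subseteq \mathbb{R} \setminus \{0\}$ be a non-empty open interval. There is $c>0$ such that, for arbitrarily large $k$, some line with slope in $I$ meets at least $c\,n^{\kappa k}$ teeth whose heights are $n^{-k}$-separated.
\end{lma}

\begin{proof}
We may assume that $I$ is bounded and bounded away from $0$. For large $k_0$ put
\[
k_1 = \lceil k_0/\theta \rceil+c_1, \qquad k = \lfloor k_1/\theta \rfloor-c_2,
\]
where $c_1,c_2$ are large integers depending only on $I$. The multiples of $n^{k_0}m^{-k_1}$ are spaced at most $m^{-c_1}$ apart, so one of them equals $1/\alpha$ for some $\alpha \in I$. That is,
\begin{equation} \label{resonance}
n^{-k_0}/\alpha \ \in \ m^{-k_1}\Z.
\end{equation}
Consider the $N^{k_0}m^{k_1-k_0}$ words $w$ of length $k_1$ whose first $k_0$ letters are arbitrary and whose remaining letters lie in row $j_0$. Fix a column with $N_{\max}$ digits. For each $w$, the teeth $S_{ww'}(J)$, where $w'$ runs over the words of length $k-k_1$ in this column, all span the width of one grid rectangle $B_w$ of width $m^{-k}$ and height $n^{-k_1}$.

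The centres of the $B_w$ are distinct points of the unit square, and they lie in a single translate of $m^{-k_1}\Z \times n^{-k_0}\Z$. By (\ref{resonance}), the function $x-y/\alpha$ takes $O(m^{k_1})$ values on them. So some line $\ell$ of slope $\alpha$ passes through at least a constant multiple of $(N/m)^{k_0}$ centres.

If $c_2$ is large, then $|\alpha|m^{-k} \geq 2n^{-k_1}$. Hence, whenever $\ell$ passes through the centre of $B_w$, it meets all $N_{\max}^{k-k_1}$ of the teeth just described. Different centres on $\ell$ have different heights, so all the teeth obtained have different strings of $k$ row digits, and their heights are $n^{-k}$-separated. Since $k_1 = \theta k+O(1)$ and $k_0 = \theta^2 k+O(1)$, their number is at least $c\,n^{\kappa k}$.
\end{proof}

Let $\mathcal{L}_w$ be the open set of non-principal lines which meet $S_w(J)$. For $l \in \mathbb{N}$, let $\mathcal{U}_{w,l}$ be the set of non-principal lines which, for some $\delta<1/l$, meet at least $\delta^{-\kappa+1/l}$ teeth of the form $S_{ww'}(J)$ with $\delta$-separated heights. This set is open.

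We claim that $\mathcal{U}_{w,l} \cap \mathcal{L}_w$ is dense in $\mathcal{L}_w$. Let $\ell_0$ meet $S_w(J)$ at $z$. Choose a long word $w'$ in row $j_0$ with $z \in S_{ww'}([0,1]^2)$. Apply Lemma \ref{teeth} to the interval of slopes which $S_{ww'}$ maps to a small interval around the slope of $\ell_0$, and take the image of the resulting line under $S_{ww'}$. For large $k$ this image belongs to $\mathcal{U}_{w,l}$. It passes close to $z$ with slope close to that of $\ell_0$, which proves the claim.

By Baire's theorem, a generic line $\ell$ meeting $J$ avoids the endpoints of all teeth, and belongs to $\mathcal{U}_{w,l}$ for every $l$ whenever it belongs to $\mathcal{L}_w$. For such a line let $E \subseteq F \cap \ell$ be the closure of the set of points where $\ell$ meets a tooth. An open set $V$ which meets $E$ contains such a point. This point is not the endpoint of any tooth, so it lies on arbitrarily short teeth. Thus $V \supseteq S_w([0,1]^2)$ for some $w$ with $\ell \in \mathcal{L}_w$, and so $\udB(E \cap V) \geq \kappa$. A non-empty compact set with this property has packing dimension at least $\kappa$, see \cite[Section 2.8]{bishopperes}. Hence $\dP(F \cap \ell) \geq \kappa$. \hfill \qed

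\end{document}
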